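\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,theorem}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}\newtheorem{rmk}[thm]{Remark}}
\newcommand{\qed}{\hfill\rule{.07in}{.1in}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof}\hspace{0.5em}}{\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of #1}\hspace{0.5em}}{\qed\vspace{1ex}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bX}{\overline X}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Operator renewal theory and the prime geodesic theorem for manifolds with cusps}
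\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use a continuous time operator renewal equation to count closed geodesics and orbit points for geometrically finite manifolds of pinched negative curvature, without assuming that the Bowen-Margulis measure is finite. Noncompact manifolds of finite volume are included, in every dimension.

For closed geodesics, we give a necessary and sufficient condition for the Margulis law $e^{\delta t}/(\delta t)$, and more generally for the law $\beta e^{\delta t}/(\delta t)$ with $\beta>0$. For orbit points, we give a necessary and sufficient condition for the count to be $e^{\delta t}$ times a regularly varying function of index greater than $-1$, and we identify this function. We also obtain asymptotics for convergent groups. In infinite measure, asymptotics of this kind were known for groups with an explicit free product structure.
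\end{abstract}

\paragraph{AMS Subject Classifications:} 37D40, 37C35, 37A40, 60K05

\vspace{-3ex}
\paragraph{Keywords:} Prime geodesic theorem, geometrically finite groups, operator renewal equation.

\section{Introduction}

The subject of this paper is the counting of closed geodesics on negatively curved manifolds with cusps. We first review the classical situation, where the Bowen-Margulis measure of the geodesic flow is finite.

Let $\Gamma\backslash X$ be a complete manifold of pinched negative curvature with universal cover $X$. Let $\Pi(t)$ be the number of oriented primitive closed geodesics of length at most $t$, and let $N(t)$ be the number of points of an orbit $\Gamma o$ within distance $t$ of $o$. For compact manifolds, Margulis~\cite{Margulis} proved that
\begin{align} \label{eq-Margulis}
\Pi(t)\sim \frac{e^{\delta t}}{\delta t}, \qquad N(t)\sim Ce^{\delta t},
\end{align}
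where $\delta$ is the critical exponent of $\Gamma$. Roblin~\cite{Roblin} obtained~\eqref{eq-Margulis} for geometrically finite manifolds with cusps whose Bowen-Margulis measure is finite. The asymptotic formulas in later extensions such as~\cite{BCZZ,ST} also require finite measure.

For geometrically finite manifolds of constant curvature, the measure is always finite. In variable curvature this can fail in two ways. The Poincar\'e series may converge at $\delta$, as discovered by Dal'bo, Otal and Peign\'e~\cite{DOP}, or it may diverge while the measure is infinite~\cite{Peigne}. Both possibilities occur in finite volume~\cite{DPPS}. The general theory~\cite{Roblin} then gives $N(t)=o(e^{\delta t})$, but no asymptotic formula.

Precise results have been obtained for particular groups with regularly varying cusps. Dal'bo, Peign\'e, Picaud and Sambusetti~\cite{DPPS} counted orbit points for certain surfaces of finite area. Vidotto~\cite{Vidotto} studied mixing, orbit points and closed geodesics for divergent Schottky groups, and the modified law $\beta e^{\delta t}/(\delta t)$ originates in his work. Convergent Schottky groups were treated in~\cite{PTV}. These arguments use the coding provided by a free product decomposition of $\Gamma$, so they do not apply, for instance, to finite volume manifolds of dimension at least three.

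Here we treat all geometrically finite manifolds with cusps. We determine exactly when the first law in~\eqref{eq-Margulis} holds, and when it holds up to a constant factor. We also characterise regular variation of $e^{-\delta t}N(t)$ with index greater than $-1$. Regularity of the cusps is not a standing hypothesis in these results: it is part of the necessary and sufficient conditions.

\subsection{Illustrative examples}

Let $N_j(t)$ be the orbit counting function of the $j$th cusp group. Suppose that
\[
N_j(t)=(c_j+o(1))\,t^{-\alpha}e^{\delta t},
\]
where $\alpha>1$ and the constants $c_j\ge0$ are not all zero. Such cusps are produced in~\cite{DPPS,Peigne,Vidotto} by altering a warping function. For divergent groups with $\alpha>2$ the measure is finite. Our results cover all the remaining cases.

\vspace{-2ex}
\paragraph{Divergent group, $1<\alpha<2$}
Here $\Pi(t)\sim(\alpha-1)e^{\delta t}/(\delta t)$ and $N(t)\sim Ct^{\alpha-2}e^{\delta t}$.

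\vspace{-2ex}
\paragraph{Divergent group, $\alpha=2$}
The measure is infinite and $N(t)\sim Ce^{\delta t}/\log t$. Nevertheless $\Pi(t)\sim e^{\delta t}/(\delta t)$.

\vspace{-2ex}
\paragraph{Convergent group}
Both $\Pi(t)$ and $N(t)$ are asymptotic to positive multiples of $t^{-\alpha}e^{\delta t}$.

\subsection{Ingredients of the proofs}

The starting point is
\begin{itemize}
\item[(i)] The operator renewal equation $\hat T=\hat U(I-\hat R)^{-1}$ of Melbourne and Terhesiu~\cite{MT}, and their method of inverting it along the imaginary axis when the roof function is nonintegrable. The use of renewal theory for orbit counting goes back to Lalley~\cite{Lalley}.
\end{itemize}
Two further components are needed.
\begin{itemize}
\item[(ii)] A free subsemigroup of $\Gamma$ that carries a positive proportion of the Poincar\'e series. It replaces the Gibbs-Markov map in~\cite{MT}. We build it by adapting the ``nice sets'' of one-dimensional dynamics~\cite{Dobbs,RL}. For a different coding in constant curvature, see~\cite{LiPan}.
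\item[(iii)] Two identities that apportion the length of a geodesic among its cusp excursions. They are geometric versions of the classical formulas $u'=u^2f'$ and $u'/u=uf'$ for $u=(1-f)^{-1}$.
\end{itemize}
Components (i) and (ii) give asymptotics in the mean, in the spirit of the convergence in density of Garsia and Lamperti~\cite{GL}. Component (iii) converts these into pointwise asymptotics and shows which conditions are necessary.

The results are stated in Section~\ref{sec-main}. Part~\ref{part-renew} contains the renewal theory and Part~\ref{part-count} contains the counting arguments.

\paragraph{Notation}
We write $a\ll b$ for $a=O(b)$, and $a\asymp b$ if $a\ll b\ll a$. The constant $C$ may change from line to line. The Dirac mass at $x$ is $D_x$. For a measure $\nu$ on $\R$ and $\psi\in C_c(\R)$, set
\[
\nu[t]_C=\nu([t-C,t+C]),\qquad \nu_\psi(t)=\int\psi(r-t)\,\nu(dr),\qquad \hat\nu(s)=\int e^{-sr}\,\nu(dr).
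\]
We use Karamata's theorems, Potter's bounds and the monotone density theorem as found in~\cite[Chapter~1]{BGT}.

\section{Statement of the main results}
\label{sec-main}

\paragraph{The group}
Let $X$ be a complete simply connected manifold with sectional curvatures bounded below and at most $-1$. Let $\bX=X\cup\partial X$ and fix $o\in X$. Throughout, $\Gamma$ is a discrete, torsion-free, nonelementary, geometrically finite group of isometries with at least one cusp. It acts minimally on its limit set $\Lambda$. Write $|g|=d(o,go)$, so $N(t)=\#\{g\in\Gamma:|g|\le t\}$. The group is {\em divergent} if $\sum_g e^{-\delta|g|}=\infty$, and {\em convergent} otherwise.

\paragraph{The boundary}
The function $\rho(x,y)=\exp\frac12(d(x,y)-d(o,x)-d(o,y))$ extends continuously to $\bX\times\bX$, vanishes only when $x=y\in\partial X$, and satisfies the triangle inequality~\cite{Bourdon,NS}. Define
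\[
\sigma(g,x)=|g|+2\log\rho(g^{-1}o,x),\quad x\in\bX.
\]
For $x\in X$ this equals $d(o,gx)-d(o,x)$. Hence $\sigma(gg',x)=\sigma(g,g'x)+\sigma(g',x)$ and
\begin{align} \label{eq-conf}
\rho(gx,gy)=e^{-(\sigma(g,x)+\sigma(g,y))/2}\rho(x,y),\qquad
\rho(gx,go)\,\rho(g^{-1}o,x)=e^{-|g|}.
\end{align}

\paragraph{Cusps}
Let $\eta_1,\dots,\eta_J$ represent the orbits of parabolic points, with stabilisers $P_1,\dots,P_J$. We use these standard consequences of geometrical finiteness~\cite{Bowditch,Roblin}.
\begin{itemize}
\item[(G1)] $P_j$ acts cocompactly on $(\Gamma o\cup\Lambda)\setminus\{\eta_j\}$. Also $\sigma(p,\eta_j)=0$ for $p\in P_j$, and $po\to\eta_j$ as $|p|\to\infty$.
\item[(G2)] There is an equivariant family of disjoint horoballs $H_\zeta$, centred at the parabolic points and disjoint from $\Gamma o$, with the following property. Outside these horoballs, geodesics with endpoints in $\Gamma o\cup\Lambda$ stay within a uniform distance of $\Gamma o$.
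\end{itemize}

\paragraph{Cusp weights}
Suppose that $\Gamma$ is divergent. Then there is a unique probability measure $\mu$ on $\Lambda$ such that
\begin{align} \label{eq-PS}
\int f\,d\mu=\int e^{-\delta\sigma(g,x)}f(gx)\,d\mu(x)\quad\text{for all $g\in\Gamma$, $f\in C(\Lambda)$},
\end{align}
and it has full support~\cite[Chapter~1]{Roblin}. The measure $\rho(\cdot,\eta_j)^{-2\delta}\mu$ on $\Lambda\setminus\{\eta_j\}$ is $P_j$-invariant. Let $\kappa_j\in(0,\infty)$ be the mass of a fundamental domain. Define
\[
m_j=\sum_{p\in P_j}|p|e^{-\delta|p|}D_{|p|},\qquad m=\sum_j\kappa_j^2m_j,\qquad M(t)=1+m([0,t]).
\]
By~\cite{DOP}, the Bowen-Margulis measure of a divergent group is finite if and only if $M$ is bounded. In that case~\eqref{eq-Margulis} holds~\cite[Chapters~4 and~5]{Roblin}.

Given $\beta>0$, we consider the following conditions.
\begin{itemize}
\item[(A)] $\Gamma$ is divergent and $M$ is regularly varying with index $1-\beta$. (This forces $\beta\le1$.)
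\item[(B1)] $\displaystyle\lim_{\epsilon\to0}\limsup_{t\to\infty}\int_{[(1-\epsilon)t,t]}\frac{m(dr)}{M(t-r)}=0$.
\item[(B2)] $\displaystyle\lim_{\epsilon\to0}\limsup_{t\to\infty}\frac{M(t)}{t}\int_{[(1-\epsilon)t,t]}\frac{(t-r)\,m(dr)}{M(t-r)^2}=0$.
\end{itemize}

\begin{thm}[Closed geodesics] \label{thm-closed}
\begin{itemize}
\item[(a)] Let $\beta>0$. Then $\Pi(t)\sim\beta e^{\delta t}/(\delta t)$ if and only if (A) and (B1) hold.
\item[(b)] Let $M_0(t)=1+\sum_jm_j([0,t])$. Then $\Pi(t)\sim e^{\delta t}/(\delta t)$ if and only if $\Gamma$ is divergent and
\begin{align} \label{eq-crit}
\lim_{t\to\infty}\;t\sum_j\sum_{p\in P_j,\;t/2\le|p|\le t}\frac{e^{-\delta|p|}}{M_0(t-|p|)}=0.
\end{align}
\end{itemize}
\end{thm}

Let $d_\beta=\beta\sin(\beta\pi)/((1-\beta)\pi)$ for $\beta<1$, and $d_1=1$.

\begin{thm}[Orbit points] \label{thm-orbit}
\begin{itemize}
\item[(a)] Let $\beta>0$. Then $e^{-\delta t}N(t)$ is regularly varying with index $\beta-1$ if and only if (A) and (B2) hold.
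\item[(b)] If these conditions hold and $M$ is unbounded, then
\[
N(t)\sim\frac{d_\beta\,e^{\delta t}}{\delta M(t)},\qquad
\frac1{N(t)}\sum_{|g|\le t}D_{(go,g^{-1}o)}\to\mu\times\mu\quad\text{weakly on $\bX\times\bX$.}
\]
\end{itemize}
\end{thm}

\begin{rmk} \label{rmk-B}
Assume (A). By Potter's bounds, (B1) implies (B2), and (B2) is automatic for $\beta>\frac12$. Both hold if $M$ is bounded, or if $m[t]_1\ll M(t)/t$. The last condition is of the type used in~\cite{Doney,Vidotto}, and it covers the divergent examples in the introduction.

Condition (B2) is the analogue of the criterion of Caravenna and Doney~\cite{CD} for the scalar strong renewal theorem. Closed geodesics correspond to the harmonic renewal measures of~\cite{GOT}.
\end{rmk}

\begin{thm}[Convergent groups] \label{thm-conv}
Suppose that $\Gamma$ is convergent and that $N_j(t)=\#\{p\in P_j:|p|\le t\}$ satisfies $N_j(t)=(c_j+o(1))a(t)e^{\delta t}$, where $a$ is regularly varying and the $c_j\ge0$ are not all zero. Then
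\[
N(t)\sim\sum_j\|v_j\|^2N_j(t),\qquad \Pi(t)\sim\sum_j\|w_j\|N_j(t),
\]
where $\|v_j\|,\|w_j\|\in(0,\infty)$ are the masses of the measures in~\eqref{eq-uvw}.
\end{thm}

\begin{rmk}
Theorem~\ref{thm-conv} gives only a sufficient condition. We do not treat divergent groups with $\beta=0$, and we obtain no error terms.
\end{rmk}

\part{Operator renewal theory on the limit set}
\label{part-renew}

In this part, we count the parabolic points belonging to one cusp. The index $j$ is fixed and omitted.

\section{Heights of parabolic points}

By (G1) and~\eqref{eq-conf}, $px\to\eta$ as $|p|\to\infty$, uniformly on compact subsets of $\bX\setminus\{\eta\}$. So $P$ acts properly there, and we can choose a continuous $\chi\ge0$ on $\bX$, with support $K\not\ni\eta$, such that $\sum_{p\in P}\chi(px)=1$ on $(\Gamma o\cup\Lambda)\setminus\{\eta\}$. In the divergent case, $\kappa=\int\chi\,\rho(\cdot,\eta)^{-2\delta}d\mu$.

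Define the {\em height} of $\zeta=g\eta$ by $\ell(\zeta)=\sigma(g,\eta)$. This is independent of the choice of $g$, and $\ell(g\zeta)=\ell(\zeta)+\sigma(g,\zeta)$ for all $g\in\Gamma$. Choose $g_\zeta\in\Gamma$ with $g_\zeta\eta=\zeta$ and $g_\zeta^{-1}o\in K$. By~\eqref{eq-conf}, uniformly in $\zeta$ and in $x$ near $\eta$,
\begin{align} \label{eq-gzeta}
\ell(\zeta)=|g_\zeta|+O(1),\qquad
\rho(g_\zeta x,\zeta)+|\sigma(g_\zeta,x)-\ell(\zeta)|\ll\rho(x,\eta).
\end{align}

The group $P$ acts freely on $\Gamma\eta\setminus\{\eta\}$ and preserves $\ell^*(\zeta)=\ell(\zeta)+2\log\rho(\zeta,\eta)$. Let $\Delta\subset K$ contain one point of each of these orbits. Define
\begin{align} \label{eq-uvw}
u=\sum_{g\in\Gamma}e^{-\delta|g|}D_{|g|},\qquad
v=\sum_{\zeta\in\Gamma\eta}e^{-\delta\ell(\zeta)}D_{\ell(\zeta)},\qquad
w=\sum_{\zeta\in\Delta}e^{-\delta\ell^*(\zeta)}D_{\ell^*(\zeta)},
\end{align}
and set $\Sigma(t)=u([0,t])$.

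\begin{prop} \label{prop-v}
\begin{itemize}
\item[(a)] $v[t]_1+w[t]_1\ll u[t]_C$ and $u[t]_1\ll v[t]_C$.
\item[(b)] If $\Gamma$ is divergent and $f\in C(\Lambda)$, then
\[
\lim_{s\to0^+}\hat u(s)^{-1}\sum_{\zeta\in\Gamma\eta}e^{-(\delta+s)\ell(\zeta)}f(\zeta)=\kappa\int f\,d\mu.
\]
In particular, $\hat v(s)\sim\kappa\hat u(s)$ and $\hat w(s)\sim\kappa^2\hat u(s)$.
\end{itemize}
\end{prop}

\begin{proof}
(a) The first estimate follows from~\eqref{eq-gzeta}. Fix $k\in\Gamma\setminus P$ and a compact $K'\not\ni\eta$ with $K'\cup kK'=\bX$. For each $g$, some $g'\in\{g,gk\}$ satisfies $g'^{-1}o\in K'$. Then $\ell(g'\eta)=|g|+O(1)$. The map $g\mapsto g'\eta$ has bounded multiplicity since $P$ acts properly. This gives the second estimate.

\noindent(b) Any weak limit of $\hat u(s)^{-1}\sum_ge^{-(\delta+s)|g|}D_{g^{-1}o}$ as $s\to0^+$ is carried by $\Lambda$ and satisfies~\eqref{eq-PS}, so it equals $\mu$. Hence
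\[
\hat v(s)=\sum_{g\in\Gamma}\chi(g^{-1}o)\rho(g^{-1}o,\eta)^{-2(\delta+s)}e^{-(\delta+s)|g|}\sim\kappa\hat u(s).
\]
Weak limits of $\hat v(s)^{-1}\sum_\zeta e^{-(\delta+s)\ell(\zeta)}D_\zeta$ also satisfy~\eqref{eq-PS}, which proves the limit formula. Finally, $\hat w(s)=\sum_{\zeta\in\Gamma\eta}\chi(\zeta)\rho(\zeta,\eta)^{-2(\delta+s)}e^{-(\delta+s)\ell(\zeta)}$.
\end{proof}

\section{The operator renewal equation}

\paragraph{A free semigroup}
Each nontrivial element of $\Gamma$ fixes at most two points of the uncountable set $\Lambda$. So we can choose distinct $\xi^+,\xi^-\in\Lambda$ with trivial stabilisers. Let $\epsilon_0=\frac14\rho(\xi^+,\xi^-)$. Call $g\in\Gamma$ {\em forward} if
\[
\rho(go,\xi^+)\le\epsilon_0,\qquad\rho(g^{-1}o,\xi^-)\le\epsilon_0,\qquad e^{-|g|}\le\epsilon_0^2/4.
\]
Given $\epsilon_1\in(0,\epsilon_0/8)$, let $B_n^\pm$ be the closed $\rho$-ball in $\Lambda$ with centre $\xi^\pm$ and radius $n\epsilon_1$. If $g$ is forward, then $\rho(g^{-1}o,\cdot)\ge2\epsilon_0$ on $B_8^+$. Hence on $B_8^+$,
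\begin{align} \label{eq-forward}
\sigma(g,\cdot)\ge\log16,\quad \sigma(g,\cdot)=|g|+O(1),\quad \Lip\sigma(g,\cdot)\ll1,\quad \Lip g\le\tfrac1{16}.
\end{align}
The same holds for $g^{-1}$ on $B_8^-$.

\begin{prop} \label{prop-dich}
We can fix $\epsilon_1$ so that if $g\neq1$ and $gB_8^\pm\cap B_8^\pm\neq\emptyset$ for both signs, then $g$ or $g^{-1}$ is forward.
\end{prop}

\begin{proof}
Since $\xi^+$ has trivial stabiliser, the least value of $|g|$ among such elements tends to infinity as $\epsilon_1\to0$. By the second identity in~\eqref{eq-conf}, each of $\xi^+,\xi^-$ is within $8\epsilon_1+e^{-|g|/2}$ of $go$ or of $g^{-1}o$. No point is within $\epsilon_0$ of both $\xi^+$ and $\xi^-$.
\end{proof}

\begin{lemma} \label{lem-nice}
There are sets $\Omega^\pm$ with $B_1^\pm\subset\Omega^\pm\subset B_2^\pm$ and the following property. If $g$ is forward and $g\Omega^\pm\cap\Omega^\pm\neq\emptyset$ for both signs, then
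\begin{align} \label{eq-nice}
g\Omega^+\subset\Omega^+,\qquad g^{-1}\Omega^-\subset\Omega^-.
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the set of forward $g$ with $g^{-1}\xi^-\in B_4^-$, and put $E_g=gB_4^+$. A {\em cluster} is a finite family of sets $E_g$, $g\in\mathcal F$, whose intersection graph is connected. We claim that a cluster lies in $gB_8^+$, where $g$ is any of its indices minimising $\sigma(g^{-1},\xi^-)$.

We argue by induction on the size. After removing $E_g$, each remaining component lies in $g'B_8^+$ for one of its indices $g'$, and meets $E_g$. Set $k=g^{-1}g'$. Then $kB_8^+$ meets $B_4^+$, and $k$ maps $g'^{-1}\xi^-\in B_4^-$ to $g^{-1}\xi^-\in B_4^-$. So $k$ or $k^{-1}$ is forward. In the second case,
\[
\sigma(g^{-1},\xi^-)=\sigma(k,g'^{-1}\xi^-)+\sigma(g'^{-1},\xi^-)>\sigma(g'^{-1},\xi^-),
\]
contrary to the choice of $g$. Hence $k$ is forward. So $kB_8^+$ has diameter at most $\epsilon_1$ and lies in $B_8^+$, proving the claim.

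In particular, clusters have diameter at most $\epsilon_1$. Let $\Omega^+$ be the union of $B_1^+$ and all clusters that meet it. Then $\Omega^+\subset B_2^+$, and each $E_g$ that meets $\Omega^+$ is contained in it. Define $\Omega^-$ symmetrically, exchanging the signs and replacing $g$ by $g^{-1}$.

If $g$ is as in the statement, then $g^{-1}$ maps a point of $B_2^-$ into $B_2^-$, so $g\in\mathcal F$ by~\eqref{eq-forward}. Thus $g\Omega^+\subset E_g\subset\Omega^+$. The other inclusion is symmetric.
\end{proof}

Let $\Gamma_+$ consist of the identity and the forward elements satisfying~\eqref{eq-nice}. Let $\cA$ be the set of nontrivial elements of $\Gamma_+$ that are not products of two nontrivial elements of $\Gamma_+$.

\begin{prop} \label{prop-free}
\begin{itemize}
\item[(a)] The sets $a\Omega^+$, $a\in\cA$, are disjoint, and $\Gamma_+$ is a semigroup freely generated by $\cA$.
\item[(b)] If $go$ and $g^{-1}o$ are sufficiently close to $\xi^+$ and $\xi^-$ respectively, then $g\in\Gamma_+$.
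\item[(c)] $\sum_{g\in\Gamma_+}e^{-(\delta+s)|g|}\asymp\hat u(s)$ for $s\in(0,1]$.
\end{itemize}
\end{prop}

\begin{proof}
(a) A product $g$ of $n\ge1$ nontrivial elements of $\Gamma_+$ satisfies~\eqref{eq-nice}, and $\sigma(g,\xi^+)\ge n\log16$. So $g\neq1$, and $g^{-1}$ is not forward since $\sigma(g^{-1},g\xi^+)<0$. By Proposition~\ref{prop-dich}, $g\in\Gamma_+$. The same inequality bounds $n$ in terms of $g$, so $\cA$ generates $\Gamma_+$.

Suppose that $a\Omega^+$ meets $a'\Omega^+$. Since $a\Omega^-\cap a'\Omega^-\supset\Omega^-$, Proposition~\ref{prop-dich} and Lemma~\ref{lem-nice} show that $a^{-1}a'$ or its inverse lies in $\Gamma_+$. Hence $a=a'$. Freeness follows.

\noindent(b) Such a $g$ is forward, and $g\xi^+\in B_1^+$, $g^{-1}\xi^-\in B_1^-$ by~\eqref{eq-conf}. Apply Lemma~\ref{lem-nice}.

\noindent(c) Given $x,y\in\Lambda$, choose $k,k'\in\Gamma$ with $kx$ close to $\xi^+$ and $k'y$ close to $\xi^-$. By (b), $kgk'^{-1}\in\Gamma_+$ whenever $(go,g^{-1}o)$ lies in a certain neighbourhood of $(x,y)$. By compactness of $\Lambda\times\Lambda$, finitely many pairs $(k,k')$ account for all but finitely many $g\in\Gamma$.
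\end{proof}

\paragraph{Renewal operators}
Let $Y=B_8^+$. By~\eqref{eq-forward}, $aY\subset Y$ for $a\in\cA$. Set $\cZ=\Gamma\eta\cap\Omega^+$ and $\cZ_0=\cZ\setminus\bigcup_{a\in\cA}a\Omega^+$. For $f\in\Lip(Y)$ and $\Re s>0$, define
\begin{gather*}
(\hat R(s)f)(y)=\sum_{a\in\cA}e^{-(\delta+s)\sigma(a,y)}f(ay),\\
\hat T(s)f=\sum_{\zeta\in\cZ}e^{-(\delta+s)\ell(\zeta)}f(\zeta),\qquad
\hat U(s)f=\sum_{\zeta\in\cZ_0}e^{-(\delta+s)\ell(\zeta)}f(\zeta).
\end{gather*}
The next result is the counterpart of the renewal equation in~\cite{MT}, with $\sigma(a,y)$ in the role of the roof function.

\begin{thm} \label{thm-renew}
$\hat T(s)=\sum_{n\ge0}\hat U(s)\hat R(s)^n=\hat U(s)(I-\hat R(s))^{-1}$ for $\Re s>0$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop-free}(a), $(a,\zeta)\mapsto a\zeta$ is a bijection from $\cA\times\cZ$ to $\cZ\setminus\cZ_0$. It increases height by $\sigma(a,\zeta)\ge\log16$, and heights are bounded below. Hence each point of $\cZ$ is uniquely of the form $g\zeta$ with $g\in\cA^n$, $n\ge0$, $\zeta\in\cZ_0$. The points with a given $n$ contribute $\hat U(s)\hat R(s)^n$. All sums converge absolutely since $\hat u(\Re s)<\infty$.
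\end{proof}

\section{Functional analytic estimates}

In this section $\Gamma$ is divergent, and operators act on $\Lip(Y)$.

\begin{prop} \label{prop-spec}
\begin{itemize}
\item[(a)] $\hat U(0)1<\infty$, and $\hat R(0)^n1\asymp1$ uniformly in $n$.
\item[(b)] For $\Re s\ge0$, the spectral radius of $\hat R(s)$ is at most $1$. For real $b\neq0$, the operator $I-\hat R(ib)$ is invertible.
\item[(c)] $1$ is a simple isolated eigenvalue of $\hat R(0)$. Its spectral projection is $f\mapsto h\int f\,d\nu_0$, where $h\asymp1$ and $\nu_0$ is a positive measure.
\end{itemize}
\end{prop}

\begin{proof}
Let $s\in(0,1]$. By Theorem~\ref{thm-renew}, \eqref{eq-forward} and Proposition~\ref{prop-free}(c), $\hat T(s)1\asymp\hat u(s)\,\hat U(s)1$. Also $\hat T(s)1\le\hat v(s)\ll\hat u(s)$. Hence $\hat U(0)1<\infty$.

Let $Z_n(s)=\sum_{g\in\cA^n}e^{-(\delta+s)|g|}$. By~\eqref{eq-forward}, $Z_{n+n'}\asymp Z_nZ_{n'}$ uniformly in $s\in[0,1]$. For $s>0$ we have $\sum_nZ_n(s)<\infty$, which forces $Z_n(s)\le C$. So $Z_n(0)\le C$. Also $\sum_nZ_n(0)=\infty$, which forces $Z_n(0)\ge C^{-1}$. This proves (a).

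It follows from (a) and~\eqref{eq-forward} that for $\Re s\ge0$,
\[
|\hat R(s)^nf|_\infty\ll|f|_\infty,\qquad \Lip(\hat R(s)^nf)\ll16^{-n}\Lip f+(1+|s|)|f|_\infty.
\]
Thus $\hat R(s)$ has bounded powers, and its essential spectral radius is at most $\frac1{16}$ by Hennion's theorem~\cite{Hennion}. A limit point of the Ces\`aro averages of $\hat R(0)^n1$ is a fixed function $h\asymp1$.

Suppose that $\hat R(ib)f=f\neq0$ and set $F=f/h$. For each $n$, $F(y)$ is a convex combination, with positive weights, of the numbers $e^{-ib\sigma(g,y)}F(gy)$, $g\in\cA^n$. If $|F|$ is maximal at $y$, then $F(gy)=e^{ib\sigma(g,y)}F(y)$ for all $g\in\Gamma_+$. The set of maximum points is therefore closed and $\Gamma_+$-invariant, so it contains the fixed point $y_g\in Y$ of each $g\in\Gamma_+\setminus\{1\}$. Hence
\[
f(y_g)\neq0,\qquad e^{ib\sigma(g,y_g)}=1.
\]
For $b=0$, the first conclusion shows that the eigenspace is one-dimensional. Bounded powers exclude a Jordan block, and the projection is a limit of Ces\`aro averages of positive operators. This proves (c).

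Finally, take $p\in P\setminus\{1\}$ and $g_n=kp^nk'^{-1}$, where $k\eta$ is close to $\xi^+$ and $k'\eta$ is close to $\xi^-$. Then $g_n\in\Gamma_+$ for large $n$, $y_{g_n}\to k\eta$ and $g_n^{-1}o\to k'\eta$. So $\sigma(g_n,y_{g_n})-|g_n|$ converges, as does $|g_n|-|p^n|=\sigma(k,p^nk'^{-1}o)+\sigma(k',p^{-n}o)$. Moreover, $|p^{n+1}|-|p^n|=\sigma(p,p^no)\to0$. Thus $\sigma(g_n,y_{g_n})$ tends to infinity with increments tending to zero. The second conclusion then forces $b=0$, proving (b).
\end{proof}

\begin{lemma} \label{lem-res}
Suppose that $\Sigma$ is regularly varying with index $\beta\in(0,1]$, and let $B>0$. Then $\|(I-\theta\hat R(ib))^{-1}\|\ll\Sigma(1/|b|)$ uniformly in $0<|b|\le B$ and $\theta\in[0,1]$.
\end{lemma}

\begin{proof}
Give $\cA\times Y$ the probability measure $\mathbb P=e^{-\delta\sigma(a,y)}h(ay)\,d\nu_0(y)$, and let $\varphi(a,y)=\sigma(a,y)$. Put $\omega(s)=1-\E e^{-s\varphi}$. For $s\in(0,1]$, we have $\omega(s)\asymp\sum_ae^{-\delta|a|}\min\{1,s|a|\}$. Estimating term by term with~\eqref{eq-forward},
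\[
\|\hat R(s)-\hat R(s')\|\ll(1+|s|)\,\omega(|s-s'|)\quad\text{for $\Re s,\Re s'\ge0$, $|s-s'|\le1$.}
\]
In particular $\hat R$ is continuous. By Proposition~\ref{prop-spec}(b) and compactness, it remains to consider small $b$.

For small $s$, let $\lambda(s)$ be the eigenvalue near $1$ and $E(s)$ its projection. First order perturbation theory gives, uniformly in $\theta$,
\begin{align} \label{eq-pert}
1-\lambda(s)=\omega(s)+O(\omega(|s|)^2),\qquad (I-\theta\hat R(s))^{-1}=(1-\theta\lambda(s))^{-1}E(s)+O(1).
\end{align}
By Theorem~\ref{thm-renew}, $\omega(s)\hat T(s)f\to(\hat U(0)h)\int f\,d\nu_0$ as $s\to0^+$. Taking $f=1$ gives $\omega(s)\hat u(s)\asymp1$. Taking a nonzero $f\ge0$ supported in $B_1^+$ and using Proposition~\ref{prop-v}(b), we see that $\omega(s)\hat u(s)$ converges. Hence $\omega$ is regularly varying at $0^+$ with index $\beta$, and $\omega(s)\asymp1/\Sigma(1/s)$.

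For $b>0$, set $F_b(x)=\mathbb P(\varphi>x/b)/\omega(b)$. Its Laplace transform at $s>0$ is $\omega(sb)/(s\omega(b))$, which tends to $s^{\beta-1}$ as $b\to0$. So $F_b(x)\,dx$ converges vaguely to the measure with that transform. Since $F_b$ decreases,
\[
\Bigl|\int_A^\infty e^{-ix}F_b(x)\,dx\Bigr|\ll F_b(A)\le A^{-1}\int_0^AF_b(x)\,dx,
\]
and the right side tends to a constant times $A^{-\beta}$. Therefore
\[
\omega(ib)/\omega(b)=i\int_0^\infty e^{-ix}F_b(x)\,dx\to i^\beta.
\]
By~\eqref{eq-pert} and complex conjugation, $|1-\lambda(ib)|\asymp1/\Sigma(1/|b|)$. To conclude, note that $|1-\lambda|\le2|1-\theta\lambda|$ whenever $|\lambda|\le1$.
\end{proof}

\section{Convergence in the mean}

For a function $\phi$ on $\Lambda\times\R$, define
\[
V_\phi(t)=\sum_{\zeta\in\Gamma\eta}e^{-\delta\ell(\zeta)}\phi(\zeta,\ell(\zeta)-t),\qquad V_\phi^T(x)=T\,\Sigma(T)^{-1}V_\phi(Tx).
\]

\begin{thm} \label{thm-mean}
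Suppose that $\Sigma$ is regularly varying with index $\beta\in(0,1]$, and let $\phi\in C_c(\Lambda\times\R)$. Then $V_\phi^T(x)\to\kappa\beta x^{\beta-1}\iint\phi\,d\mu\,dr$ in $L^1[0,1]$ as $T\to\infty$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop-v}(b), $\hat u(s)^{-1}\int e^{-st}V_\phi(t)\,dt\to\kappa\iint\phi\,d\mu\,dr$. Karamata's Tauberian theorem, applied to the positive and negative parts of $\phi$, shows that $\int_0^xV_\phi^T$ has the required limit for each $x$. So it suffices to show that $\phi$ is {\em tame}, meaning that every sequence $V_\phi^{T_n}$ with $T_n\to\infty$ has a subsequence converging in $L^1[0,1]$.

We allow all continuous $\phi$ with $\|\phi\|_*=\sup(1+|r|)^4|\phi(\zeta,r)|<\infty$. By Proposition~\ref{prop-v}(a), for $T\ge1$,
\[
\|V_\phi^T\|_{L^1[0,1]}\ll\|\phi\|_*\sum_{n\ge1}n^{-4}\,\Sigma(T+n+C)/\Sigma(T)\ll\|\phi\|_*.
\]
Hence the tame functions form a closed subspace. Also, $V_\phi$ is unchanged if $\phi$ is replaced by $e^{-\delta\sigma(g,\zeta)}\phi(g\zeta,r+\sigma(g,\zeta))$, and the translates of the interior of $B_1^+$ cover $\Lambda$. By a partition of unity and approximation, we may suppose that $\phi(\zeta,r)=f(\zeta)\psi(r)$. Here $f$ is Lipschitz and supported in $B_1^+$, and $\psi(r)=\int e^{-ibr}\check\psi(b)\,db$ with $\check\psi$ smooth and supported in $[-B,B]$.

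Sorting the points of $\cZ$ as in the proof of Theorem~\ref{thm-renew}, we obtain $V_\phi=\sum_{n\ge0}V_n$, where
\[
V_n(t)=\int e^{ibt}\check\psi(b)\,\hat U(ib)\hat R(ib)^nf\,db.
\]
By Proposition~\ref{prop-spec}(a), $\|V_n\|_{L^1(\R)}\ll1$. Fix an integer $q$ with $(q+1)\beta>2$. Given $\epsilon\in(0,1)$, put $L=\epsilon\Sigma(T)$ and $V^\sharp=\sum_n(1-e^{-n/L})^qV_n$. For large $T$,
\begin{align} \label{eq-bad}
\|V_\phi-V^\sharp\|_{L^1(\R)}\ll\sum_{n\ge0}e^{-n/L}\ll\epsilon\Sigma(T).
\end{align}

Let $S(x)=(I-e^{-x}\hat R(ib))^{-1}$ for $x>0$. Since $S'=S-S^2$, Lemma~\ref{lem-res} gives $\|S^{(q)}\|\ll\Sigma(1/|b|)^{q+1}$. Up to sign, $\sum_ne^{-nx}(1-e^{-n/L})^q\hat R(ib)^n$ is the $q$th difference of $S$ with step $1/L$. So its norm is
\[
\ll\min\{\Sigma(1/|b|),\,L^{-q}\Sigma(1/|b|)^{q+1}\}.
\]
This bounds the derivative of $\sum_ne^{-nx}(1-e^{-n/L})^qV_n$ uniformly in $x$. Letting $x\to0$ and using Karamata's theorem,
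\begin{align} \label{eq-good}
\Lip V^\sharp\ll\int_0^{1/T}b\,\Sigma(1/b)\,db+L^{-q}\int_{1/T}^Bb\,\Sigma(1/b)^{q+1}\,db\ll\epsilon^{-q}T^{-2}\Sigma(T).
\end{align}
By~\eqref{eq-bad} and~\eqref{eq-good}, for large $T$ the function $V_\phi^T$ is within $O(\epsilon)$ in $L^1[0,1]$ of a function with bounded $L^1$ norm and Lipschitz constant $O(\epsilon^{-q})$. Since $\epsilon$ is arbitrary, $\phi$ is tame by the Arzel\`a-Ascoli theorem.
\end{proof}

\part{Closed geodesics and orbit points}
\label{part-count}

In this part, we prove the results stated in Section~\ref{sec-main}. Closed geodesics are recorded by the measure
\[
z=\sum_\tau\sum_{n\ge1}\tau e^{-\delta n\tau}D_{n\tau},
\]
where $\tau$ runs with multiplicity over the lengths of oriented primitive closed geodesics. The terms with $n\ge2$ contribute at most $t\,\Pi(t/2)$ to $\sum_{n\tau\le t}\tau$. By partial summation, for any regularly varying function $a$,
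\begin{align}
\Pi(t)\sim a(t)e^{\delta t}/(\delta t)\quad&\Longleftrightarrow\quad z_\psi(t)/a(t)\to{\textstyle\int\psi}\ \text{ for all $\psi\in C_c(\R)$},\label{eq-Pi}\\
N(t)\sim a(t)e^{\delta t}/\delta\quad&\Longleftrightarrow\quad u_\psi(t)/a(t)\to{\textstyle\int\psi}\ \text{ for all $\psi\in C_c(\R)$}.\label{eq-N}
\end{align}

\section{Decomposition into cusp excursions}

\subsection{Estimates for one excursion}

In this subsection we continue to omit the index $j$.

\begin{prop} \label{prop-time}
Let $K'\subset\bX\setminus\{\eta\}$ be compact. For $x,y\in K'\setminus H_\eta$ and $p\in P$, the geodesic from $x$ to $py$ spends time $|p|+O(1)$ in $H_\eta$.
\end{prop}

\begin{proof}
Set $I=\rho(x,py)/(\rho(x,\eta)\rho(py,\eta))$. Compare the triangle with vertices $x,py,\eta$ to a tripod. Along the geodesic, the Busemann function at $\eta$ is within $O(1)$ of a V-shaped function with slopes $\pm1$ and minimum $-\log I$. So the time spent in $H_\eta$ is $2\max\{\log I,0\}+O(1)$. By~\eqref{eq-conf},
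\[
I=e^{|p|/2}\,\frac{\rho(p^{-1}o,y)\,\rho(x,py)}{\rho(x,\eta)\,\rho(y,\eta)}.
\]
The fraction is bounded above, and tends to $1$ uniformly as $|p|\to\infty$.
\end{proof}

\begin{prop} \label{prop-exc}
\begin{itemize}
\item[(a)] Each pair $(\gamma,\zeta)\in\Gamma\times\Gamma\eta$ determines unique $p\in P$, $\zeta'\in\Gamma\eta$ with $\gamma=g_\zeta pg_{\zeta'}^{-1}$. The segment $[o,\gamma o]$ spends time $|p|+O(1)$ in $H_\zeta$. As $|p|\to\infty$, uniformly in $\zeta,\zeta'$,
\[
|\gamma|=\ell(\zeta)+|p|+\ell(\zeta')+o(1),\qquad\rho(\gamma o,\zeta)+\rho(\gamma^{-1}o,\zeta')\to0.
\]
\item[(b)] Each element of $\Gamma\setminus P$ is conjugate under $P$ to exactly one element $\gamma=g_\zeta p$ with $\zeta\in\Delta$, $p\in P$. For large $|p|$, uniformly in $\zeta$, this element is hyperbolic with translation length $\ell^*(\zeta)+|p|+o(1)$, and its axis spends time $|p|+O(1)$ in $H_\eta$. If $|p|\le A$ and $\gamma$ is hyperbolic, then this time is bounded in terms of $A$.
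\end{itemize}
\end{prop}

\begin{proof}
(a) Necessarily $\zeta'=\gamma^{-1}\zeta$, and then $g_\zeta^{-1}\gamma g_{\zeta'}\in P$. For the time, apply Proposition~\ref{prop-time} to $g_\zeta^{-1}o$ and $g_{\zeta'}^{-1}o$. The point $x=pg_{\zeta'}^{-1}o$ tends to $\eta$ uniformly, $\gamma o=g_\zeta x$, and
$|\gamma|=\sigma(g_\zeta,x)+|p|+\sigma(g_{\zeta'},p^{-1}o)$.
Now use~\eqref{eq-gzeta}, for $\gamma$ and for $\gamma^{-1}$.

\noindent(b) An element of $\Gamma\setminus P$ has exactly one $P$-conjugate that maps $\eta$ into $\Delta$. This gives the first assertion. For $\zeta\in\Delta$, the points $g_\zeta\eta$ and $g_\zeta^{-1}o$ lie in $K$. By~\eqref{eq-conf}, $g_\zeta o$ and $g_\zeta^{-1}\eta$ also stay away from $\eta$.

As $|p|\to\infty$, we have $\rho(\gamma o,\zeta)\to0$, $\gamma^{-1}o\to\eta$ and $|\gamma|=\ell(\zeta)+|p|+o(1)$. By~\eqref{eq-conf}, $\gamma$ contracts a small ball around $\zeta$ into itself, and $\gamma^{-1}$ does the same around $\eta$. So $\gamma$ is hyperbolic with fixed points $\gamma^+$ near $\zeta$ and $\gamma^-$ near $\eta$. Its translation length is
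\[
\sigma(\gamma,\gamma^+)=|\gamma|+2\log\rho(\gamma^{-1}o,\gamma^+)=\ell^*(\zeta)+|p|+o(1).
\]
Also $\gamma^-=p^{-1}y$, where $y=g_\zeta^{-1}\gamma^-$ is near $g_\zeta^{-1}\eta$. So Proposition~\ref{prop-time} applies to the axis.

If $|p|\le A$, the points $\gamma^{\pm1}o$ stay away from $\eta$. By~\eqref{eq-conf}, each fixed point of $\gamma$ is within $e^{-|\gamma|/2}$ of one of them. Apart from finitely many $\gamma$, the last assertion follows from Proposition~\ref{prop-time} applied with the identity of $P$.
\end{proof}

\subsection{Summing over excursions}

Fix a large $A$, and call an excursion {\em long} if the associated element $p$ has $|p|>A$. By (G2) and Proposition~\ref{prop-exc}, outside its long excursions a segment $[o,\gamma o]$ or an axis stays within a distance $C_A$ of $\Gamma o$. Hence
\begin{align} \label{eq-cut1}
|\gamma|=\sum_j\sum_{g_\zeta pg_{\zeta'}^{-1}=\gamma,\;|p|>A}(|p|+O(1))+\vartheta(\gamma),
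\end{align}
where $0\le\vartheta(\gamma)\le2C_A\#\{g:|g|+|g^{-1}\gamma|\le|\gamma|+2C_A\}$. The $O(1)$ terms are independent of $A$.

Next, let $\mathcal C$ be the conjugacy class of $\gamma^n$, where $\gamma$ is primitive with translation length $\tau$. The centraliser of $\gamma^n$ is $\langle\gamma\rangle$. So the $\langle\gamma\rangle$-orbits in $\Gamma\eta_j$ correspond to the $P_j$-conjugacy classes in $\mathcal C$, and
\begin{align} \label{eq-cut2}
\tau=\sum_j\sum_{\zeta\in\Delta_j,\;g_\zeta p\in\mathcal C,\;|p|>A}(|p|+O(1))+\vartheta(\mathcal C),
\end{align}
where $0\le\vartheta(\mathcal C)\le2C_A\#\{g\in\mathcal C:|g|\le n\tau+2C_A\}$.

For $\phi\in C_c(\bX\times\bX\times\R)$, write $\bar\phi=\iiint\phi\,d\mu\,d\mu\,dr$ when $\Gamma$ is divergent, and define
\begin{align*}
G_\phi(t)&=\sum_{\gamma\in\Gamma}e^{-\delta|\gamma|}\phi(\gamma o,\gamma^{-1}o,|\gamma|-t),\\
W_{j,\phi}(t)&=\sum_{\zeta,\zeta'\in\Gamma\eta_j}e^{-\delta(\ell(\zeta)+\ell(\zeta'))}\phi(\zeta,\zeta',\ell(\zeta)+\ell(\zeta')-t).
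\end{align*}
We regard $\psi\in C_c(\R)$ as a function of the last variable, so $G_\psi=u_\psi$. Given $\phi\ge0$, choose $\psi_0\in C_c(\R)$, $\psi_0\ge0$, equal to $1$ within distance $1$ of the projection of $\supp\phi$ to $\R$. For $\epsilon>0$, set $\phi^-=\max\{\phi-\epsilon,0\}$ and $\phi^+=\phi+\epsilon\psi_0$.

\begin{lemma} \label{lem-cut}
Let $\phi,\psi\ge0$ and $\epsilon>0$. There exist $A,C$ such that for large $t$,
\begin{gather*}
\sum_j\int_{r>A}\!W_{j,\phi^-}(t-r)\,m_j(dr)\le tG_\phi(t)\le\sum_j\int_{r>A}\!W_{j,\phi^+}(t-r)\,m_j(dr)+C(u*u)[t]_C,\\
\sum_j\int_{r>A}\!w_{j,\psi^-}(t-r)\,m_j(dr)\le z_\psi(t)\le\sum_j\int_{r>A}\!w_{j,\psi^+}(t-r)\,m_j(dr)+Cu[t]_C.
\end{gather*}
\end{lemma}

\begin{proof}
Multiply~\eqref{eq-cut1} by $t|\gamma|^{-1}e^{-\delta|\gamma|}\phi(\gamma o,\gamma^{-1}o,|\gamma|-t)$ and sum over $\gamma\neq1$. Put $l=\ell(\zeta)+|p|+\ell(\zeta')$. For large $A$ and $t$, Proposition~\ref{prop-exc}(a) and uniform continuity of $\phi$ show that the contribution of $(\zeta,p,\zeta')$ lies between the two numbers $|p|e^{-\delta l}\phi^\pm(\zeta,\zeta',l-t)$. The terms $\vartheta(\gamma)$ contribute at most $C(u*u)[t]_C$. For the second line, multiply~\eqref{eq-cut2} by $e^{-\delta n\tau}\psi(n\tau-t)$, sum over $\mathcal C$, and use Proposition~\ref{prop-exc}(b).
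\end{proof}

\begin{lemma} \label{lem-RV}
\begin{itemize}
\item[(a)] If $\Gamma$ is convergent, then $s\hat z(s)\to0$ as $s\to0^+$.
\item[(b)] Let $\Gamma$ be divergent with $M$ unbounded, and let $\beta>0$. Condition (A) holds if and only if $\Sigma$ is regularly varying with index $\beta$, and also if and only if $s\hat z(s)\to\beta$ as $s\to0^+$. In that case, $\Sigma(t)\sim d_\beta t/(\beta M(t))$.
\end{itemize}
\end{lemma}

\begin{proof}
Sum~\eqref{eq-cut1} against $e^{-(\delta+s)|\gamma|}$ and~\eqref{eq-cut2} against $e^{-(\delta+s)n\tau}$. For $s\in(0,1]$,
\[
-\hat u'=(1+o_A(1))\sum_j\hat m_j\hat v_j^2+O_A(\hat u^2),\qquad
\hat z=(1+o_A(1))\sum_j\hat m_j\hat w_j+O_A(\hat u),
\]
where $o_A(1)\to0$ as $A\to\infty$ uniformly in $s$. In the convergent case, $\hat u$ and $\hat w_j$ are bounded and $s\hat m_j(s)\to0$ by dominated convergence. This proves (a).

In case (b), $\hat m(s)\to\infty$, so Proposition~\ref{prop-v}(b) yields
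\[
(1/\hat u)'\sim\hat m,\qquad\hat z\sim\hat m\hat u\sim-\hat u'/\hat u.
\]
By the monotone density theorem and its converse, $s\hat z(s)\to\beta$ if and only if $\hat u$ is regularly varying at $0^+$ with index $-\beta$. This is equivalent to the condition on $\Sigma$. It implies $\hat m(s)\sim\beta/(s\hat u(s))$, and hence (A). Conversely, (A) gives regular variation of $\hat u$ on integrating $(1/\hat u)'\sim\hat m$ from $0$. Finally, Karamata's Tauberian theorem gives $\beta t\sim\beta!\,(1-\beta)!\,\Sigma(t)M(t)$, and $\beta!\,(1-\beta)!=\beta^2/d_\beta$.
\end{proof}

\section{Proof of Theorem~\ref{thm-orbit}}

In the three lemmas of this section, we assume that (A) holds and $M$ is unbounded. Define
\[
\bar u(t)=d_\beta1_{\{t\ge0\}}/M(t),\qquad\bar u_1=\bar u,\qquad\bar u_2=\bar u*\bar u,\qquad n_1(t)=\beta,\qquad n_2(t)=t\bar u(t).
\]
Then $\beta\Sigma(t)\sim t\bar u(t)$ and $\bar u_2(t)\asymp t/M(t)^2$. For $k=1,2$, condition (B$k$) says that $\cD_k=0$, where
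\[
\cD_k=\lim_{\epsilon\to0}\limsup_{t\to\infty}n_k(t)^{-1}\int_{[(1-\epsilon)t,t]}\bar u_k(t-r)\,m(dr).
\]

\begin{lemma} \label{lem-conv}
Let $F_j:\R\to[0,\infty)$ be measurable, locally bounded and zero near $-\infty$. Fix $A,L\ge0$ and put $I(t)=\sum_j\int_{r>A}F_j(t-r)\,m_j(dr)$.
\begin{itemize}
\item[(a)] If $\liminf F_j/\bar u_k\ge\kappa_j^2L$ for all $j$, then $\liminf I/n_k\ge L$.
\item[(b)] If in addition $F_j\ge c\,\bar u_k$ on $[B,\infty)$, where $c,B>0$, then $\limsup I/n_k\ge L+c'\cD_k$. Here $c'>0$ depends only on $c$ and $B$.
\item[(c)] If $\limsup F_j/\bar u_k\le\kappa_j^2L$ for all $j$ and $\cD_k=0$, then $\limsup I/n_k\le L$.
\end{itemize}
\end{lemma}

\begin{proof}
The rescaled measures $m(t\,dx)/M(t)$ converge vaguely to $d(x^{1-\beta})$, interpreted as $D_0$ if $\beta=1$. Also $\bar u(tx)/\bar u(t)\to x^{\beta-1}$, in $L^1[0,1]$ and locally uniformly on $(0,\infty)$. The convolution of these two limits is the constant $\beta/d_\beta$. Since $M$ is unbounded, the range $r\le A$ is negligible. Hence for $k=1,2$,
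\[
\lim_{\epsilon\to0}\lim_{t\to\infty}n_k(t)^{-1}\int_{(A,(1-\epsilon)t)}\bar u_k(t-r)\,m(dr)=1.
\]
This deals with the range $r<(1-\epsilon)t$ and proves (a). On the remaining range, use $F_j(r)\gg\bar u_k(r-B)$ for (b), and $F_j(r)\ll\bar u_k(r+C)$ with $C$ large for (c).
\end{proof}

\begin{lemma} \label{lem-pair}
Let $\phi\in C_c(\bX\times\bX\times\R)$, $\phi\ge0$.
\begin{itemize}
\item[(a)] $\liminf W_{j,\phi}/\bar u_2\ge\kappa_j^2\bar\phi$ and $\liminf G_\phi/\bar u\ge\bar\phi$.
\item[(b)] If $u[t]_1\ll\bar u(t)$ for $t\ge0$, then $W_{j,\phi}/\bar u_2\to\kappa_j^2\bar\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
First let $\phi(x,y,r)=f_1(x)f_2(y)(\psi_1*\psi_2)(r)$, with continuous $f_i\ge0$ and $0\le\psi_i\in C_c(\R)$. Then $W_{j,\phi}=V_1*V_2$, where $V_i=V_{f_i\psi_i}$. The part of this convolution over $[0,t]$ equals
\[
t^{-1}\Sigma(t)^2\int_0^1V_1^t(x)V_2^t(1-x)\,dx,
\]
while $\bar u_2(t)\sim t^{-1}\Sigma(t)^2\int_0^1\beta^2x^{\beta-1}(1-x)^{\beta-1}\,dx$. By Theorem~\ref{thm-mean}, the integrand converges in measure. Fatou's lemma gives the first bound in (a) for these $\phi$. Using partitions of unity, a general $\phi\ge0$ is approximated from below by finite sums of such products, so the bound holds in general. The bound for $G_\phi$ follows from Lemmas~\ref{lem-cut} and~\ref{lem-conv}(a) on letting $\epsilon\to0$.

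Under the hypothesis of (b), Proposition~\ref{prop-v}(a) and Potter's bounds give $V_i^t(x)\ll x^{\beta/2-1}$ on $(0,1]$. The part of the convolution outside $[0,t]$ is $O(\bar u(t))=o(\bar u_2(t))$. So (b) holds for products by dominated convergence. In general, choose a product $\phi_1\ge\phi$ and apply (a) to $\phi$ and $\phi_1-\phi$.
\end{proof}

\begin{lemma} \label{lem-local}
If (B2) holds, then $u[t]_1\ll\bar u(t)$ for $t\ge0$, and $G_\phi/\bar u\to\bar\phi$ for all $\phi\in C_c(\bX\times\bX\times\R)$.
\end{lemma}

\begin{proof}
Let $u_n=u([n,n+1))$ and $Q(t)=\max_{0\le n\le t}u_n/\bar u(n)$. Since $u_n\le\Sigma(n+1)$, we have $Q(t)\ll1+t$. By Proposition~\ref{prop-v}(a), there is $\psi\in C_c(\R)$ such that $u_n\le v_{1,\psi}(t)$ for $t\in[n,n+1]$. Hence by Theorem~\ref{thm-mean},
\[
u_n\le C\bar u(n)+e_n,\qquad\text{where}\quad e_n\ge0,\quad\sum_{i\le n}e_i=o(n\bar u(n)).
\]
For $\epsilon'\in(0,\frac12)$, we apply this to the indices $i>\epsilon'n$ and obtain
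\[
\sum_{i\le n/2}u_iu_{n-i}\ll Q(n)\bar u(n)\Bigl(\Sigma(\epsilon'n+1)+\sum_{i\le n}e_i\Bigr)+\bar u(\epsilon'n)\Sigma(n+1).
\]
Now $\Sigma(\epsilon'n+1)\sim\epsilon'^\beta\Sigma(n)$. So for every $\epsilon>0$ there is $C_\epsilon$ such that
\[
\sum_{i=0}^nu_iu_{n-i}\le(C_\epsilon+\epsilon Q(n))\,\bar u_2(n+1)\quad\text{for all $n\ge0$.}
\]

Apply Lemma~\ref{lem-cut} with a fixed $\phi\ge1_{[0,1]}(r)$ and a fixed $\phi^+$. Both $W_{j,\phi^+}(r)$ and $(u*u)[r]_C$ are $\ll(C_\epsilon+\epsilon Q(r+C'))\bar u_2(r+C')$, where $C'$ and the implied constant do not depend on $\epsilon$. By Lemma~\ref{lem-conv}(c) with $F_j(r)=\bar u_2(r+C')$,
\[
nu_n\ll(C_\epsilon+\epsilon Q(n+C'))\,n\bar u(n)
\]
for large $n$. Taking $\epsilon$ small gives $Q(t)\le C+\frac12Q(t+C')$ for all $t\ge0$. Iterating and using $Q(t)\ll1+t$, we obtain $Q\le2C$. This is the first assertion.

Lemma~\ref{lem-pair}(b) now applies, and $(u*u)[t]_C\ll\bar u_2(t)=o(n_2(t))$. For $\phi\ge0$, Lemmas~\ref{lem-cut} and~\ref{lem-conv}(c) give $\limsup G_\phi/\bar u\le\overline{\phi^+}$. Let $\phi^+$ decrease to $\phi$ and combine with Lemma~\ref{lem-pair}(a). General $\phi$ follow by linearity.
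\end{proof}

\begin{pfof}{Theorem~\ref{thm-orbit}}
Suppose that (A) and (B2) hold. If $M$ is bounded, then $\beta=1$ and~\eqref{eq-Margulis} applies. Otherwise, the upper bound in Lemma~\ref{lem-local} allows us to take $\phi(x,y,r)=f(x,y)e^{\delta r}1_{\{r\le0\}}$ in that lemma, by approximation. This yields (b), and hence sufficiency in (a).

Conversely, suppose that $a(t)=\delta e^{-\delta t}N(t)$ is regularly varying with index $\beta-1$. By~\eqref{eq-N}, $\Sigma(t)\sim ta(t)/\beta$, so $\Gamma$ is divergent. If $M$ is bounded, then $\beta=1$ by~\eqref{eq-Margulis}, and (A), (B2) hold. Otherwise, Lemma~\ref{lem-RV} gives (A) and $a\sim\bar u$.

Fix a nonzero $\psi\ge0$ in $C_c(\R)$. Then $tG_\psi/n_2\to\int\psi$. We apply Lemma~\ref{lem-conv}(b) to $F_j=W_{j,\psi^-}$. The hypotheses hold by Lemma~\ref{lem-pair}(a), and $c,B$ can be chosen independent of small $\epsilon$ because $\psi^-$ increases as $\epsilon$ decreases. By Lemma~\ref{lem-cut},
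\[
\textstyle\int\psi\ge\int\psi^-+c'\cD_2.
\]
Letting $\epsilon\to0$ gives $\cD_2=0$.
\end{pfof}

\section{Proof of Theorem~\ref{thm-closed}}

\begin{cor} \label{cor-w}
Assume (A) with $M$ unbounded, and let $0\le\psi\in C_c(\R)$. Then $\liminf w_{j,\psi}/\bar u\ge\kappa_j^2\int\psi$. If (B2) holds, then $w_{j,\psi}/\bar u\to\kappa_j^2\int\psi$.
\end{cor}

\begin{proof}
Omit the index $j$. We use $\chi$ once to select cosets $gP$ and once to select $P$-orbits of parabolic points. This gives $w_\psi(t)=\sum_{g\in\Gamma}e^{-\delta|g|}\phi(g\eta,g^{-1}o,|g|-t)$, where
\[
\phi(x,y,r)=\frac{\chi(x)\chi(y)}{\rho(x,\eta)^{2\delta}\rho(y,\eta)^{2\delta}}\,\psi\bigl(r+2\log\rho(x,\eta)+2\log\rho(y,\eta)\bigr).
\]
Note that $\bar\phi=\kappa^2\int\psi$. If $g^{-1}o\in K$, then $\rho(g\eta,go)\ll e^{-|g|}$ by~\eqref{eq-conf}. Hence for each $\epsilon>0$, $G_{\phi^-}\le w_\psi\le G_{\phi^+}$ for large $t$. Apply Lemmas~\ref{lem-pair}(a) and~\ref{lem-local}.
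\end{proof}

\begin{pfof}{Theorem~\ref{thm-closed}(a)}
For divergent groups with $M$ bounded, both sides of the equivalence hold precisely when $\beta=1$. So we exclude this case.

Suppose that (A) and (B1) hold. Then so does (B2) by Remark~\ref{rmk-B}, and $u[t]_C\ll\bar u(t)\to0$ by Lemma~\ref{lem-local}. Insert Corollary~\ref{cor-w} into the second line of Lemma~\ref{lem-cut}, and use Lemma~\ref{lem-conv}(a,c) with $k=1$. We obtain $z_\psi(t)\to\beta\int\psi$, and the formula for $\Pi$ follows from~\eqref{eq-Pi}.

Conversely, suppose that $\Pi(t)\sim\beta e^{\delta t}/(\delta t)$. Then $z_\psi(t)\to\beta\int\psi$, so $s\hat z(s)\to\beta$. By Lemma~\ref{lem-RV}, $\Gamma$ is divergent and (A) holds. Fix a nonzero $\psi\ge0$. By the lower bound in Corollary~\ref{cor-w}, Lemma~\ref{lem-conv}(b) applies to $F_j=w_{j,\psi^-}$, with $c,B$ independent of small $\epsilon$. Lemma~\ref{lem-cut} gives $\int\psi\ge\int\psi^-+c'\cD_1$. Hence $\cD_1=0$.
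\end{pfof}

\begin{pfof}{Theorem~\ref{thm-closed}(b)}
Let $\Gamma$ be divergent. Since $M\asymp M_0$, condition~\eqref{eq-crit} is equivalent to
$\int_{[t/2,t]}M(t-r)^{-1}m(dr)\to0$.
This implies (B1), and also $M(t)-M(t/2)=o(M(t))$. As $M$ is monotone, it is slowly varying.

Conversely, if $M$ is slowly varying, the part of the integral over $[t/2,(1-\epsilon)t]$ is at most $(M(t)-M(t/3))/M(\epsilon t)$, which tends to zero. The rest is controlled by (B1). Now apply part (a) with $\beta=1$.
\end{pfof}

\section{Proof of Theorem~\ref{thm-conv}}

In this section $u$ is a finite measure. So $v_j$ and $w_j$ are finite, and $m_j([0,t])=o(t)$. We may suppose that $a$ is positive and continuous on $[0,\infty)$. The hypothesis on $N_j$ gives
\begin{align} \label{eq-mj}
m_{j,\psi}(t)=\bigl(\delta c_j{\textstyle\int\psi}+o(1)\bigr)\,ta(t),\quad\psi\in C_c(\R).
\end{align}

\begin{prop} \label{prop-ua}
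$u[t]_1\ll a(t)$ for $t\ge0$.
\end{prop}

\begin{proof}
Let $Q(t)=\sup_{0\le r\le t}u[r]_1/a(r)$, which grows at most polynomially. In a convolution evaluated near $t$, one of the variables is at least $t/4$. Hence, for a suitable $C'$,
\[
(u*u)[t]_C\ll Q(t+C')a(t),\qquad(m_j*u*u)[t]_C\ll ta(t)+o(t)\,Q(t+C')a(t).
\]
By Lemma~\ref{lem-cut} and Proposition~\ref{prop-v}(a), $u[t]_1/a(t)\le C+o(1)Q(t+C')$. Thus $Q(t)\le C+\frac12Q(t+C')$ for all $t\ge0$, and iteration shows that $Q$ is bounded.
\end{proof}

\begin{pfof}{Theorem~\ref{thm-conv}}
Let $\nu$ be $v_j*v_j$ or $w_j$. It is finite, and $\nu[t]_1\ll a(t)$ by Propositions~\ref{prop-v}(a) and~\ref{prop-ua}. We claim that
\[
\iint_{r>A}\psi(x+r-t)\,\nu(dx)\,m_j(dr)=\bigl(\delta c_j\|\nu\|{\textstyle\int\psi}+o(1)\bigr)\,ta(t).
\]
Indeed, the range $x\le t/2$ gives the main term by~\eqref{eq-mj} and dominated convergence. The range $x>t/2$ contributes $O(a(t)m_j([0,t]))=o(ta(t))$.

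The remainders in Lemma~\ref{lem-cut} are $O(a(t))$. Letting $\epsilon\to0$ in that lemma, we obtain
\[
\frac{u_\psi(t)}{a(t)}\to\delta\sum_jc_j\|v_j\|^2\int\psi,\qquad\frac{z_\psi(t)}{ta(t)}\to\delta\sum_jc_j\|w_j\|\int\psi.
\]
The result follows from~\eqref{eq-N} and~\eqref{eq-Pi}.
\end{pfof}

\begin{thebibliography}{99}

\bibitem{BGT} N.~H. Bingham, C.~M. Goldie and J.~L. Teugels. {\em Regular Variation}. Cambridge Univ. Press, 1987.

\bibitem{BCZZ} P.-L. Blayac, R. Canary, F. Zhu and A. Zimmer. Counting, mixing and equidistribution for GPS systems with applications to relatively Anosov groups. arXiv:2404.09718.

\bibitem{Bourdon} M. Bourdon. Structure conforme au bord et flot g\'eod\'esique d'un CAT($-1$)-espace. {\em Enseign. Math.} {\bf 41} (1995).

\bibitem{Bowditch} B.~H. Bowditch. Geometrical finiteness with variable negative curvature. {\em Duke Math. J.} {\bf 77} (1995).

\bibitem{CD} F. Caravenna and R. Doney. Local large deviations and the strong renewal theorem. {\em Electron. J. Probab.} {\bf 24} (2019).

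\bibitem{DOP} F. Dal'bo, J.-P. Otal and M. Peign\'e. S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis. {\em Israel J. Math.} {\bf 118} (2000).

\bibitem{DPPS} F. Dal'bo, M. Peign\'e, J.-C. Picaud and A. Sambusetti. Convergence and counting in infinite measure. {\em Ann. Inst. Fourier} {\bf 67} (2017).

\bibitem{Dobbs} N. Dobbs. Nice sets and invariant densities in complex dynamics. {\em Math. Proc. Cambridge Philos. Soc.} {\bf 150} (2011).

\bibitem{Doney} R.~A. Doney. One-sided local large deviation and renewal theorems in the case of infinite mean. {\em Probab. Theory Related Fields} {\bf 107} (1997).

\bibitem{GL} A. Garsia and J. Lamperti. A discrete renewal theorem with infinite mean. {\em Comment. Math. Helv.} {\bf 37} (1962/63).

\bibitem{GOT} P. Greenwood, E. Omey and J.~L. Teugels. Harmonic renewal measures. {\em Z. Wahrsch. Verw. Gebiete} {\bf 59} (1982).

\bibitem{Hennion} H. Hennion. Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens. {\em Proc. Amer. Math. Soc.} {\bf 118} (1993).

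\bibitem{Lalley} S.~P. Lalley. Renewal theorems in symbolic dynamics, with applications to geodesic flows, non-Euclidean tessellations and their fractal limits. {\em Acta Math.} {\bf 163} (1989).

\bibitem{LiPan} J. Li and W. Pan. Exponential mixing of geodesic flows for geometrically finite hyperbolic manifolds with cusps. {\em Invent. Math.} {\bf 231} (2023).

\bibitem{Margulis} G.~A. Margulis. Applications of ergodic theory to the investigation of manifolds of negative curvature. {\em Funct. Anal. Appl.} {\bf 3} (1969).

\bibitem{MT} I. Melbourne and D. Terhesiu. Operator renewal theory for continuous time dynamical systems with finite and infinite measure. {\em Monatsh. Math.} {\bf 182} (2017). arXiv:1404.2508.

\bibitem{NS} B. Nica and J. \v{S}pakula. Strong hyperbolicity. {\em Groups Geom. Dyn.} {\bf 10} (2016).

\bibitem{Peigne} M. Peign\'e. On some exotic Schottky groups. {\em Discrete Contin. Dyn. Syst.} {\bf 31} (2011).

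\bibitem{PTV} M. Peign\'e, S. Tapie and P. Vidotto. Counting for some convergent groups. {\em Ann. Inst. Fourier} {\bf 70} (2020).

\bibitem{RL} J. Rivera-Letelier. A connecting lemma for rational maps satisfying a no-growth condition. {\em Ergodic Theory Dynam. Systems} {\bf 27} (2007).

\bibitem{Roblin} T. Roblin. Ergodicit\'e et \'equidistribution en courbure n\'egative. {\em M\'em. Soc. Math. Fr.} {\bf 95} (2003).

\bibitem{ST} B. Schapira and S. Tapie. Narrow equidistribution and counting of closed geodesics on noncompact manifolds. {\em Groups Geom. Dyn.} {\bf 15} (2021).

\bibitem{Vidotto} P. Vidotto. Ergodic properties of some negatively curved manifolds with infinite measure. {\em M\'em. Soc. Math. Fr.} {\bf 160} (2019).

\end{thebibliography}

\end{document}
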